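\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\M}{{\mathbf M}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\OO}{{\mathcal O}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Exc}{Exc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{TermCon}{Termination Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\begin{document}

\title[Termination for pairs with nef anticanonical class]{On Termination for\\ pairs with nef anticanonical class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every Minimal Model Program of a projective klt pair with nef anti-log canonical class terminates, in every dimension. The number of steps is bounded in terms of the dimension and the Cartier index alone. For arbitrary klt boundaries on a projective manifold with nef anticanonical class, we reduce termination to the Calabi--Yau factors of the manifold.
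\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Lazi\'c and Meng \cite{LM19} reduced Nonvanishing and the existence of good minimal models for uniruled pairs to statements about non-uniruled pairs. Nonvanishing and Abundance have since been proved over $\C$, see \cite{OAI26a,CP26,LA26}. This paper concerns the part of the Minimal Model Program (MMP) which remains open.

\begin{TermCon}
Let $(X,\Delta)$ be a projective klt pair. Then every $(K_X+\Delta)$-MMP has finitely many steps.
\end{TermCon}

The conjecture is known in low dimensions: see \cite{OAI26c} for fourfolds, and \cite{Tra26,Ji26} for results in dimensions $5$ and $6$. In arbitrary dimension, Hashizume \cite{Has26} proved it when $\Delta$ is big, following work of Han, Qi and Zhuang \cite{HQZ25}. We do not prove the conjecture in general. We prove it, in a uniform form, for a basic class of pairs which satisfies no bigness assumption.

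\begin{thm}\label{main}
For all positive integers $n$ and $m$ there is an integer $N(n,m)$ with the following property. Let $(X,\Delta)$ be a projective klt pair of dimension $n$ such that $-m(K_X+\Delta)$ is a nef Cartier divisor. Then every $(K_X+\Delta)$-MMP has at most $N(n,m)$ steps.
\end{thm}

The extremal rays may be chosen arbitrarily, and $X$ need not be $\Q$-factorial or rationally connected. The pair may have infinitely many negative extremal rays and no klt Calabi--Yau complement; both happen on the blowup of $\mathbb P^2$ at nine very general points. The bound must depend on $m$, because toric del Pezzo surfaces have unbounded Picard number. For manifolds we obtain:

\begin{coro}
Let $X$ be a projective manifold of dimension $n$ with $-K_X$ nef. Then every $K_X$-MMP has at most $N(n,1)$ steps.
\end{coro}

Next we allow boundaries which are unrelated to $-K_X$. Let $X$ be a projective manifold with $-K_X$ nef. By \cite[Theorem 1.4]{CH19} and the Beauville--Bogomolov decomposition, some finite \'etale cover of $X$ is a product
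\begin{equation}\label{eq:product}
X'\times Y_1\times\dots\times Y_k.
\end{equation}
Here $X'$ is a locally trivial fibration over an abelian variety with rationally connected fibre, and each $Y_j$ is a simply connected irreducible symplectic or Calabi--Yau manifold. The following is a counterpart, for termination, of the reductions to the non-uniruled case in \cite{LM19}.

\begin{thm}\label{main2}
Let $X$ be a projective manifold with $-K_X$ nef. The Termination conjecture for klt pairs with rational boundaries on the factors $Y_j$ in \eqref{eq:product} implies the Termination conjecture for all klt pairs $(X,\Gamma)$ with $\Gamma$ rational.
\end{thm}

\begin{coro}\label{uncond}
Let $X$ be a projective manifold with $-K_X$ nef, and assume that each $Y_j$ in \eqref{eq:product} is symplectic or has dimension at most $5$. Then every MMP of a klt pair $(X,\Gamma)$ with $\Gamma$ rational terminates.
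\end{coro}

Nefness of $-(K_X+\Delta)$ is not preserved by flips. What is preserved is a Calabi--Yau structure in the sense of generalised pairs. In Section \ref{sec:rc} we show that the rationally connected models carrying such a structure are bounded. In Section \ref{sec:main} we show that, on a quasi-\'etale cover, every step of the MMP takes place in all fibres of the MRC fibration at once. Stringy invariants then bound the number of steps.

The closest earlier results on boundedness are the following. Birkar \cite{Bir23} bounded rationally connected Calabi--Yau pairs up to isomorphism in codimension one, which gives no control on flips. The cone conjecture and boundedness for usual rationally connected Calabi--Yau pairs are treated in \cite{CC26}, and Calabi--Yau generalised surface pairs are studied in \cite{LSX26}. Our induction uses towers of Fano fibrations, an idea from \cite{DS21,Bir23}, together with Shokurov's polytopes. The strategy of deducing termination from boundedness appears in \cite{HQZ25}.

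All our results use the recent Nonvanishing theorem, through Theorem \ref{thm:mm}. Theorem \ref{main2} also uses Landi's recent proof of the lower semicontinuity of minimal log discrepancies \cite{Lan26}; Theorem \ref{main} does not.

\section{Preliminaries}

We work over $\C$. Apart from total spaces and bases of families, varieties are normal and projective. We follow \cite{KM98} for pairs and \cite{Nak04} for the negative part $N_\sigma$. A \emph{birational contraction} is a birational map which extracts no divisor. Local triviality refers to the analytic topology.

A birational contraction $Y\dashrightarrow X$ is the \emph{ample model} of a big $\R$-divisor $L$ if, on a common resolution $(p,q)\colon W\to Y\times X$, we have $p^*L\sim_\R q^*H+F$ with $H$ ample and $F\geq0$ exceptional over $X$. The ample model is unique.

It is convenient to allow steps which are not extremal.

\begin{defi}
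Let $(X,\Delta)$ be a klt pair with $\Delta$ rational. A \emph{step} of a $(K_X+\Delta)$-MMP is a diagram of birational morphisms
$$X\xrightarrow{\ g\ }Z\xleftarrow{\ g^+\ }X^+$$
such that $g$ is not an isomorphism, $-(K_X+\Delta)$ is $g$-ample, $g^+$ contracts no divisor, and $K_{X^+}+\Delta^+$ is $g^+$-ample, where $\Delta^+$ is the pushforward of $\Delta$. An \emph{MMP} is a sequence of steps.
\end{defi}

Thus $X^+$ is the relative Proj over $Z$ of the log canonical algebra. Flips and divisorial contractions are steps.

\begin{lemma}\label{lem:lift}
Let $(X_i,\Delta_i)$ be the pairs in an MMP of $(X,\Delta)$.
\begin{enumerate}
\item[(a)] If $\mu\colon\widetilde X\to X$ is finite and quasi-\'etale, then the normalisations of the $X_i$ in $\C(\widetilde X)$ form an MMP of $(\widetilde X,\mu^*\Delta)$ of the same length.
\item[(b)] If $X$ is $\Q$-factorial and the MMP is infinite, then $(X,\Delta)$ has an infinite MMP consisting of extremal flips and divisorial contractions.
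\end{enumerate}
\end{lemma}

\begin{proof}
Each $X\dashrightarrow X_i$ is a birational contraction, so the covers in (a) are quasi-\'etale. Normalising the bases $Z_i$ as well gives the required diagrams.

For (b), suppose we have a crepant birational morphism to $(X_i,\Delta_i)$ from a $\Q$-factorial klt pair. By \cite{BCHM} an extremal MMP of that pair over $Z_i$ terminates. It has at least one step, and its output has a crepant morphism to $(X_{i+1},\Delta_{i+1})$. Now iterate.
\end{proof}

We use generalised pairs $(X,B+\M)$ as in \cite{BZ16}, and write $M_X$ for the trace of $\M$ on $X$. The nef part is always a non-negative real combination of nef Cartier divisors on some resolution.

\begin{thm}\label{thm:mm}
Every $\Q$-factorial generalised klt pair has an extremal MMP which ends with a minimal model or a Mori fibre space.
\end{thm}

\begin{proof}
Smooth varieties with pseudoeffective canonical class have minimal models, also in the relative setting, by \cite{OAI26a,LA26}; compare \cite[Section 2]{LM19}. Hence so do pseudoeffective generalised pairs \cite{LT22,TX24}, and then an MMP with scaling terminates by \cite[Theorem 4.1]{HL22}. The non-pseudoeffective case is \cite[Lemma 4.4]{BZ16}.
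\end{proof}

The next statement is a version of Shokurov's geography of models. It matters for us that finiteness holds up to the boundary of the big cone.

\begin{lemma}\label{lem:geo}
Let $Y$ be $\Q$-factorial. Let $\mathcal C$ be a rational polytope of generalised klt structures $(Y,\Gamma_u+\M_u)$, and set $L_u=K_Y+\Gamma_u+M_{u,Y}$. Then the set of $u\in\mathcal C$ for which $L_u$ is big is a finite union of relatively open polytopes, on each of which the ample model of $L_u$ exists and is constant.
\end{lemma}

\begin{proof}
We first show, by induction on $\dim\mathcal C$, that there are finitely many birational contractions such that for each $u$ one of them is the output of an $L_u$-MMP. By compactness we may work near a point $u_0$.

Run an $L_{u_0}$-MMP as in Theorem \ref{thm:mm}. It is a partial $L_u$-MMP for $u$ near $u_0$. If it ends with a Mori fibre space, we are done. Otherwise, after replacing $Y$ and shrinking $\mathcal C$, we may assume that $L_{u_0}$ is nef. By \cite[Section 3]{HL22} the nef locus in $\mathcal C$ is a rational polytope, and negative extremal rays have length at most $2\dim Y$. Write $L_{u_0}$ as a positive combination of nef Cartier divisors. Then there is $\alpha>0$ such that $L_{u_0}\cdot C\geq\alpha$ for every curve $C$ with $L_{u_0}\cdot C>0$.

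Fix $0<\lambda<\alpha/(\alpha+2\dim Y)$. Choose a rational polytope $\mathcal C'\subseteq u_0+\lambda(\mathcal C-u_0)$ which is a neighbourhood of $u_0$ in $\mathcal C$. By the bound on lengths, every $L_u$-negative extremal ray with $u\in\mathcal C'$ is $L_{u_0}$-trivial. The nef Cartier divisors above descend along its contraction, so the same holds at all later steps. Every $u\in\mathcal C'\setminus\{u_0\}$ lies on a segment $(u_0,u_1]$ with $u_1$ in a proper face of $\mathcal C'$. A complete $L_{u_1}$-MMP is then a complete $L_u$-MMP, and we apply the induction hypothesis to these faces.

Now let $Y\dashrightarrow Y'$ be one of the finitely many outputs. The points $u$ for which this map is $L_u$-non-positive and the pushforward $L'_u$ is nef form a polytope. On the relative interior of each of its faces the divisors $L'_u$ vanish on the same curves, and either all or none of them are big. If they are big, they are semiample by the Basepoint free theorem, and they define the same contraction.
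\end{proof}

\begin{defi}
Let $\G(n,m)$ be the set of generalised klt pairs $(X,B+\M)$ of dimension $n$ such that $X$ is rationally connected, $K_X+B+M_X\sim_\Q0$, the divisor $mB$ is integral, and $m\M$ is given by a nef Cartier divisor on a resolution.
\end{defi}

Pushing a member of $\G(n,m)$ forward along a birational contraction gives a crepant pair, which again lies in $\G(n,m)$. We collect the known results on boundedness which we need.

\begin{thm}\label{thm:known}
Fix positive integers $n,m,r$ and real numbers $\varepsilon,v>0$.
\begin{enumerate}
\item[(a)] \textup{\cite[Lemma 2.48]{Bir19}} The log discrepancies of the members of $\G(n,m)$ are bounded away from zero.
\item[(b)] \textup{\cite{Bir23,OAI26b}} There is $m_0=m_0(n)$ such that $m_0K_X\sim0$ for every rationally connected klt variety $X$ of dimension $n$ with $K_X\equiv0$.
\item[(c)] \textup{\cite[Theorem 1.5]{FM23}, \cite[Theorem 1.6]{BZ16}} There is $m'=m'(n,m)$ such that, if $(X,B+\M)\in\G(n,m)$ and $X\to V$ is a Fano type fibration with $\dim V>0$, then the canonical bundle formula makes $V$ a member of $\G(\dim V,m')$.
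\item[(d)] \textup{\cite[Theorem 2.2]{Bir24}} Consider generalised $\varepsilon$-lc pairs $(X,B+\M)$ of dimension $n$ and fibrations $f\colon X\to V$ with $K_X+B+M_X\sim_\R f^*L$. Assume there is a very ample $G$ on $V$ with $G^{\dim V}\leq r$ and $G-L$ ample. Let $0\leq\Delta\leq B$ have all non-zero coefficients equal to $\frac12$, with $-(K_X+\Delta)$ big over $V$. Then the couples $(X,\Supp\Delta)$ are bounded.
\item[(e)] \textup{\cite[Theorem 1.5]{Bir21}} Let $(W,\Theta)$ be log smooth of dimension $n$ with $\Theta$ reduced. Let $N_j$ be nef Cartier divisors on $W$ such that $0<\vol(K_W+\Theta+\sum N_j)<v$. Then there is a log smooth couple $(Y,\Sigma)$, in a bounded family depending only on $n$ and $v$, and a birational map $Y\dashrightarrow W$, such that:
\begin{itemize}
\item $\Sigma$ contains the exceptional divisors of this map and the transform of $\Theta$;
\item each $N_j$ descends, as a b-divisor, to a divisor $N_{j,Y}$ on $Y$;
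\item $A-\sum N_{j,Y}$ is pseudoeffective for some very ample $0\leq A\leq\Sigma$.
\end{itemize}
\end{enumerate}
\end{thm}

We end with two criteria for termination. The first rests on the well-known monotonicity of Batyrev's stringy invariants.

\begin{lemma}\label{lem:stringy}
Let $\mathcal B$ be a log bounded set of klt pairs with coefficients in $\frac1m\mathbb Z$. Then the MMPs all of whose pairs lie in $\mathcal B$ have bounded length.
\end{lemma}

\begin{proof}
Let $p\colon W\to X$ be a log resolution of a klt pair $(X,\Delta)$, and write $p^*(K_X+\Delta)=K_W+\sum(1-a_j)E_j$. Let $E_J^\circ$ be the open strata of $\sum E_j$, and let $P$ denote the virtual Poincar\'e polynomial. By \cite{Bat99} the function
$$P_{\rm st}(X,\Delta;t)=\sum_J P(E_J^\circ;t)\prod_{j\in J}\frac{t^2-1}{t^{2a_j}-1}$$
does not depend on $W$. Compute it for both sides of a step on a common log resolution. By the Negativity lemma no $a_j$ decreases, and at least one increases. We have $P(E_J^\circ;t)>0$ for $t\gg0$ whenever $E_J^\circ\neq\emptyset$. So $P_{\rm st}$ strictly decreases for $t\gg0$, and the pairs in an MMP have pairwise distinct functions $P_{\rm st}$.

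It remains to see that only finitely many functions occur on $\mathcal B$. By Noetherian induction and finite base change, we reduce to one family with a simultaneous log resolution over a connected base. The polynomials $P(E_J^\circ;t)$ are then constant. By the Negativity lemma on the geometric generic fibre, we may also assume that there are flat families of contracted curves on which the exceptional divisors define linearly independent intersection functionals. The $a_j$ therefore solve a fixed linear system which has at most one solution.
\end{proof}

\begin{thm}\label{thm:index}
Let $(X_i,\Gamma_i)$ be the pairs in an extremal MMP of a $\Q$-factorial klt pair. If $k(K_{X_i}+\Gamma_i)$ is Cartier for some $k>0$ and all $i$, then the MMP is finite.
\end{thm}

\begin{proof}
Shokurov \cite{Sho04} shows that a sequence of flips terminates if minimal log discrepancies are lower semicontinuous and those of the pairs in the sequence satisfy the ascending chain condition. The first condition is \cite{Lan26}. The second holds because these numbers lie in $\frac1k\mathbb Z\cap[0,\dim X_0]$, the upper bound being a consequence of semicontinuity.
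\end{proof}

\section{Rationally connected Calabi--Yau generalised pairs}\label{sec:rc}

We first make Lemma \ref{lem:geo} uniform in families. The difficulty is that nefness is not a Zariski open condition. Step 3 below uses a device from \cite[Proposition 2.5]{Tra26}.

\begin{prop}\label{prop:family}
Fix $n,k,r$ and $\delta>0$. Then there is $r'$ with the following property. Let $(Y,\Sigma)$ be log smooth of dimension $n$ with $\Sigma$ reduced, and let $N_0,\dots,N_k$ be nef Cartier divisors on $Y$. Assume that $A^n$, $\Sigma\cdot A^{n-1}$ and all $N_j\cdot A^{n-1}$ are at most $r$ for some very ample $A$. Let $Y\dashrightarrow X$ be the ample model of a big divisor
$$L=K_Y+\Gamma+\sum s_jN_j,\qquad 0\leq\Gamma\leq(1-\delta)\Sigma,\quad 0\leq s_j\leq2.$$
Then there are a common resolution $(p,q)\colon W\to Y\times X$ and a very ample divisor $G\geq0$ on $X$ such that
$$G^n\leq r',\qquad p^*N_j\cdot(q^*G)^{n-1}\leq r',\qquad q\big(\Exc(q)\cup p^{-1}(\Sigma)\big)\subseteq\Supp G.$$
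\end{prop}

\begin{proof}
We may assume that $n\geq2$ and that $\delta$ is rational.

\medskip

\emph{Step 1.}
The divisors $K_Y+(n+2)A$ and $K_Y+(n+2)A+N_j$ are very ample of bounded degree \cite[Example 1.8.23]{Laz04}. Hence the data $(Y,\Sigma,N_j)$ occur as fibres of a family $\mathcal Y\to T$ of finite type, over some subset $T_0\subseteq T$. By Noetherian induction we may assume that $T$ is a smooth variety in which $T_0$ is dense, and we may replace $T$ by a dense open subset of a finite cover. So we assume that $(\mathcal Y,\Sigma)$ is log smooth over $T$ and that its strata have irreducible fibres. Let $\eta$ be the geometric generic point of $T$. Each $N_j$ is nef on $Y_\eta$, because it is nef on one fibre and ampleness is an open condition.

Let $\mathcal C$ be the box of parameters $u=(\Gamma,s_j)$. Apply Lemma \ref{lem:geo} to $Y_\eta$. For each of the finitely many resulting relatively open polytopes $\mathcal P$, spread out the ample model and a common log resolution to $(p,q)\colon\mathcal W\to\mathcal Y\times_T\mathcal X$. We obtain
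$$p^*L_u=q^*H_u+F_u\qquad\text{for }u\in\mathcal P,$$
where $H_u$ and $F_u$ are affine in $u$, the divisor $H_u$ is ample on $X_\eta$, and $F_u\geq0$ is $q$-exceptional. After shrinking $T$ we may assume that:
\begin{enumerate}
\item[(i)] the union of $p^{-1}(\Sigma)$ and the exceptional divisors is log smooth over $T$, and its strata have irreducible fibres;
\item[(ii)] each $X_t$ is normal, $Y_t\dashrightarrow X_t$ is a birational contraction, and $q$-exceptional divisors restrict to $q_t$-exceptional divisors;
\item[(iii)] $H_{u_0}$ is ample on every $X_t$, for one chosen point $u_0\in\mathcal P$.
\end{enumerate}
After a further shrinking, a divisor $G$ with the required properties exists on all fibres of these finitely many families. It therefore suffices to prove the following for $t\in T_0$: if $L_u$ is big on $Y_t$, then $u$ lies in one of the polytopes $\mathcal P$, and $H_u$ is ample on $X_t$.

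\medskip

\emph{Step 2.}
We recall \cite[Theorem 1.8]{HMX13} and \cite[Lemma 2.3.2]{HMX18}. Let $(\mathcal V,\Delta)$ be log smooth and projective over $T$, with irreducible fibres and rational coefficients in $[0,1)$. Then $\vol(K_{V_t}+\Delta_t)$ is independent of $t$, and $N_\sigma(K_{V_t}+\Delta_t)$ is the restriction to $V_t$ of the closure of the negative part on the generic fibre.

These statements also apply, near a given $t$, to $K_{\mathcal V}+\Delta+N$ if $N$ is a $\Q$-divisor which is ample on $V_t$. Indeed, over a neighbourhood of $t$ we can add a general divisor $\Q$-linearly equivalent to $N$ to the boundary.

Now fix $t\in T_0$. Since each $N_j$ is nef on $Y_t$, the divisor $L_u$ is a limit of divisors of this form. By continuity, $L_u$ has the same volume on $Y_t$ and on $Y_\eta$. So if $L_u$ is big on $Y_t$, then $u$ lies in some $\mathcal P$.

\medskip

\emph{Step 3.}
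We show that $H_u$ is nef on $X_t$ for every $u\in\mathcal P$. Let $w\in W_t$ be a closed point. After an \'etale base change, choose a section of $\mathcal W\to T$ through $w$ which lies in a single open stratum of the divisor in (i). Let $\beta\colon\mathcal W'\to\mathcal W$ be its blowup, with exceptional divisor $P$. Log smoothness over $T$ is preserved. The ramification formula gives
$$L':=K_{\mathcal W'}+\Gamma'+\sum s_j\beta^*p^*N_j=\beta^*q^*H_u+F',$$
where $\Gamma'$ has coefficients in $[0,1)$ and $F'\geq0$ is exceptional over $\mathcal X$. Thus $N_\sigma(L'_\eta)=F'_\eta$.

Approximate $L'$ as in Step 2. The negative parts of the approximations on the generic fibre eventually lie in the augmented base locus of $L'_\eta$. So they are supported on the exceptional divisors over $\mathcal X$, which are smooth over $T$ with distinct irreducible fibres. The coefficients of $N_\sigma$ are continuous on the big cone, hence Step 2 gives $N_\sigma(L'_t)=F'_t$. On the other hand, by (ii) and \cite[Lemma III.5.14]{Nak04},
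$$N_\sigma(L'_t)=N_\sigma(\beta_t^*q_t^*H_{u,t})+F'_t.$$
Comparing the coefficients of $P_t$, we see that the big divisor $q_t^*H_{u,t}$ has asymptotic multiplicity zero at $w$. As $w$ is arbitrary, this divisor is nef by \cite[Theorem B]{ELMNP}.

Finally, every $u\in\mathcal P\setminus\{u_0\}$ lies in the interior of a segment joining $u_0$ to another point of $\mathcal P$. By (iii), $H_u$ is ample on $X_t$.
\end{proof}

The next theorem says in particular that $\G(n,m)$ is log bounded. The decomposition of $D$ is included because the induction needs it.

\begin{thm}\label{thm:bounded}
For all $n$ and $m$ there is $r$ with the following property. Let $(X,B+\M)\in\G(n,m)$ and let $D$ be an ample $\R$-divisor on $X$. Then there exist:
\begin{enumerate}
\item[(a)] a very ample divisor $G\geq0$ on $X$ with $G^n\leq r$ and $\Supp B\subseteq\Supp G$;
\item[(b)] a resolution $\nu\colon\widetilde X\to X$ and at most $r$ nef Cartier divisors $N_j$ on $\widetilde X$ with $N_j\cdot(\nu^*G)^{n-1}\leq r$;
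\item[(c)] real numbers $s_j\geq0$ and an $\R$-divisor $E\geq0$ supported on $\nu^{-1}(\Supp G)$ such that $\nu^*D\sim_\R E+\sum s_jN_j$.
\end{enumerate}
\end{thm}

\begin{proof}
We argue by induction on $n$. The case $n=1$ is clear. Below, ``bounded'' means bounded in terms of $n$ and $m$.

\medskip

\emph{Step 1.}
We construct a crepant birational morphism $\pi\colon X_1\to X$ such that $X_1$ is $\Q$-factorial, $K_{X_1}$ is not pseudoeffective, $(X_1,B_1+\M)\in\G(n,m_1)$ with $m_1$ bounded, and every $\pi$-exceptional divisor is a component of $B_1$.

A small $\Q$-factorialisation has these properties unless $B_1=0$ and $M_{X_1}\equiv0$. In that case $\M$ is numerically trivial by the Negativity lemma, and $K_{X_1}\equiv0$. Since $X_1$ is uniruled, it is not canonical. We then extract one divisor of log discrepancy less than $1$. Its coefficient has bounded denominator by Theorem \ref{thm:known}(b).

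By Theorem \ref{thm:known}(a), fix $0<\varepsilon\leq\frac12$ such that all members of $\G(n,m_1)$ are generalised $\varepsilon$-lc.

\medskip

\emph{Step 2.}
Let $\tau>0$ be minimal such that $K_{X_1}+\tau\pi^*D$ is pseudoeffective. As $\pi^*D$ is big and semiample, by \cite{BCHM} this divisor has a good minimal model $X_1\dashrightarrow X_2$. Its transform on $X_2$ is $\R$-linearly equivalent to $f^*D_V$, where $f\colon X_2\to V$ is a fibration and $D_V$ is ample. We have $\dim V<n$, the variety $X_2$ is of Fano type over $V$, and $(X_2,B_2+\M)\in\G(n,m_1)$.

By Theorem \ref{thm:known}(c) we may apply the induction hypothesis to $V$ and $D_V$. We get $G_V$, a resolution $\nu_V\colon\widetilde V\to V$, and a decomposition
$$\nu_V^*D_V\sim_\R E_V+\sum_{j=1}^k t_jN_j$$
with $k$ bounded. If $V$ is a point, we take all these data to be zero.

Let $G'\in|G_V|$ be general. Apply Theorem \ref{thm:known}(d) to $(X_2,B_2+\frac12f^*G'+\M)$ with $\Delta=\frac12f^*G'$. This gives a very ample divisor $A$ on $X_2$ such that $A^n$ and $f^*G_V\cdot A^{n-1}$ are bounded. Since $K_{X_2}+(n+1)A$ is pseudoeffective and $B_2+M_{X_2}\equiv-K_{X_2}$, the $A$-degrees of $B_2$ and $M_{X_2}$ are bounded. By Siu's inequality \cite[Theorem 2.2.15]{Laz04}, the divisors $c\,\nu_V^*G_V-N_j$ are big for some bounded $c$. Hence the pullbacks of the $N_j$ have bounded $A$-degree as well.

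\medskip

\emph{Step 3.}
Let $W$ be a sufficiently high log resolution which dominates $X_1$, $X_2$ and $\widetilde V$, and to which $\M$ descends. Set $N_0=m_1M_W$. We view all $N_j$ as nef divisors on $W$, and write $N_{j,X}$ for their traces on $X$. Let $\Theta$ be the reduced divisor on $W$ consisting of the exceptional divisors over $X_2$ and the transform of $\Supp(B_2+f^*G_V)$.

On $W$, the pullback of $K_{X_1}+\tau\pi^*D$ is $\R$-linearly equivalent to the pullback of $D_V$ plus an effective divisor exceptional over $X_2$. Add $B_1+M_{X_1}\sim_\Q-K_{X_1}$, push forward to $X$ and divide by $\tau$. We obtain
\begin{equation}\label{eq:decomp}
D\sim_\R D':=E_X+\sum_{j=0}^k s_jN_{j,X},
\end{equation}
where $s_j\geq0$, $E_X\geq0$, and the transform of $E_X$ on $W$ is supported on $\Theta$. We have no control over the coefficients here, and we will not need any.

\medskip

\emph{Step 4.}
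Let $A_W$ be the pullback of $A$. The divisor
$$K_W+\Theta+\sum N_j+(n+2)A_W$$
is big, and by Step 2 its intersection with $A_W^{n-1}$ is bounded. Its volume is therefore bounded by the Khovanskii--Teissier inequality. Theorem \ref{thm:known}(e) gives a bounded log smooth model $(Y,\Sigma)$, to which the $N_j$ descend as nef divisors $N_{j,Y}$ of bounded degree.

Let $(Y,B_Y+\M)$ be the sub-pair crepant to $(X,B+\M)$. By construction, $\Sigma$ contains $\Supp B_Y$ and all divisors on $Y$ which are exceptional over $X$. Moreover, $B_Y\leq(1-\varepsilon)\Sigma$.

Let $P$ be a prime divisor on $X$ which is exceptional over $Y$, and write $a$ for log discrepancies. As $\M$ descends to $Y$, we have
$$1\geq a(P,Y,B_Y)\geq a(P,Y,\Sigma)+\varepsilon\operatorname{ord}_P\Sigma.$$
If $\operatorname{ord}_P\Sigma=0$, then the right-hand side is at least $2$. Hence $\operatorname{ord}_P\Sigma>0$, the integer $a(P,Y,\Sigma)$ vanishes, and $\operatorname{ord}_P\Sigma\leq1/\varepsilon$. All such divisors are extracted by a bounded number of blowups of strata.

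Perform these blowups, and replace $\Sigma$ by its reduced preimage. The data remain bounded. Now $Y\dashrightarrow X$ is a birational contraction, and $\Sigma$ supports both the transform $E_Y$ of $E_X$ and the transform of $B$.

\medskip

\emph{Step 5.}
We show that $X$ is one of the ample models in Proposition \ref{prop:family}. Write $B_Y=B_Y^+-B_Y^-$ as the difference of its positive and negative parts. Let $\Xi$ be the sum of the prime divisors on $Y$ which are exceptional over $X$; it supports $B_Y^-$. For $s>0$ set
$$\Gamma=B_Y^++\tfrac\varepsilon4\Xi+sE_Y,\qquad L=K_Y+\Gamma+M_Y+s\sum s_jN_{j,Y}.$$
For small $s$ we have $\Gamma\leq(1-\frac\varepsilon2)\Sigma$, and the coefficients of the $N_{j,Y}$ in $L$ are at most $2$. Since $K_Y+B_Y+M_Y\sim_\Q0$,
$$L\sim_\R L':=B_Y^-+\tfrac\varepsilon4\Xi+s\Big(E_Y+\sum s_jN_{j,Y}\Big).$$

Let $(p,q)$ be a common resolution of $Y$ and $X$, and set $F=p^*L'-sq^*D'$. This divisor is $q$-exceptional by \eqref{eq:decomp}. Its pushforward $p_*F$ equals $B_Y^-+\frac\varepsilon4\Xi$ plus $s$ times a fixed divisor supported on $\Xi$. So $p_*F\geq0$ for small $s$. As $-F$ is $p$-nef, the Negativity lemma gives $F\geq0$. Thus $Y\dashrightarrow X$ is the ample model of $L$.

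Take $(p,q)$ and $G$ from Proposition \ref{prop:family}, and set $\nu=q$. Then (a) holds, and (b) holds for the divisors $p^*N_{j,Y}$. Finally, set $E=q^*D'-\sum s_jp^*N_{j,Y}$. Then $q_*E=E_X\geq0$ and $-E$ is $q$-nef, so $E\geq0$. Its support lies in $\Exc(q)\cup p^{-1}(\Sigma)$. This gives (c).
\end{proof}

\begin{coro}\label{cor:rc}
Theorem \ref{main} holds if $X$ is rationally connected.
\end{coro}

\begin{proof}
Let $\M$ be the b-divisor given by $-(K_X+\Delta)$. Then $(X,\Delta+\M)\in\G(n,m)$. Hence $(X_i,\Delta_i+\M)\in\G(n,m)$ for every pair $(X_i,\Delta_i)$ in the MMP. Apply Theorem \ref{thm:bounded} and Lemma \ref{lem:stringy}.
\end{proof}

\section{Termination for pairs with nef anticanonical class}\label{sec:main}

Without rational connectedness, the varieties in Theorem \ref{main} are not bounded. We will instead compare the MMP with the MMP on a fibre.

\begin{lemma}\label{lem:trivial}
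Let $(X,\Gamma)$ be a klt pair with $\Gamma$ rational. Let $f\colon X\to Y$ be a locally trivial fibration whose fibre $F$ satisfies $H^1(F,\OO_F)=0$, and let $X\to Z\leftarrow X^+$ be a step of a $(K_X+\Gamma)$-MMP over $Y$. Let $U\subseteq Y$ be a contractible Stein open set with $f^{-1}(U)\simeq F\times U$.

Then every line bundle on $F\times U$ is pulled back from $F$, and over $U$ the step is the product of $U$ with a diagram $F\to Z_F\leftarrow F^+$. In particular, $X^+\to Y$ is locally trivial.
\end{lemma}

\begin{proof}
We have $H^1(F\times U,\OO)=0$ and $H^2(F\times U,\mathbb Z)=H^2(F,\mathbb Z)$, so the first claim follows from the exponential sequence. The variety $Z$ is the relative Proj over $Y$ of the section algebra of a line bundle on $X$. The variety $X^+$ is the relative Proj over $Z$ of the section algebra of a Cartier multiple of $K_X+\Gamma$. Over $U$ both line bundles come from $F$, so both constructions are products.
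\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $(X_i,\Delta_i)$ be the pairs in the MMP, with contractions $g_i\colon X_i\to Z_i$.

\medskip

\emph{Step 1.}
By the structure theorem of Matsumura and Wang \cite[Theorem 1.1]{MW21}, some finite quasi-\'etale cover of $(X,\Delta)$ is a locally trivial fibration of pairs over a klt variety $Y$ with $K_Y\equiv0$, with rationally connected fibres. By Lemma \ref{lem:lift}(a) we may replace $X$ by this cover. This changes neither $m$ nor the length of the MMP.

We prove the following by induction on $i$; it holds for $i=0$.

\medskip

\emph{Claim.} The map $f_i\colon(X_i,\Delta_i)\dashrightarrow Y$ is a morphism and a locally trivial fibration of pairs.

\medskip

\emph{Step 2.}
Assume the claim for $i$. We show that $f_i$ contracts every $(K_{X_i}+\Delta_i)$-negative extremal ray $R$.

Suppose not, and let $L$ be a nef divisor which vanishes on the Mori cone exactly along $R$. Then $L$ is $f_i$-ample by Kleiman's criterion. After scaling $L$, we may assume that $L-(K_{X_i}+\Delta_i)$ is ample. For small rational $\lambda>0$ set $H=L-(1-\lambda)(K_{X_i}+\Delta_i)$. Then $H$ is ample, and
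$$K_{X_i}+\Delta_i+H=L+\lambda(K_{X_i}+\Delta_i)$$
is $f_i$-ample and negative on $R$.

Let $T$ be the normalisation of a curve spanning $R$, and let $h\colon(X_T,\Delta_T)\to T$ be the base change of $f_i$ by $T\to Y$. By local triviality $(X_T,\Delta_T)$ is klt, and $K_{X_T/T}+\Delta_T$ is the pullback of $K_{X_i}+\Delta_i-f_i^*K_Y$. The morphism $X_T\to X_i$ is finite, so the pullback of $H$ is ample. Choose an effective divisor $H_T$ in its $\Q$-linear system such that $(X_T,\Delta_T+H_T)$ is klt.

The divisor $J=K_{X_T/T}+\Delta_T+H_T$ is $h$-ample. For sufficiently divisible $k$, the bundle $h_*\OO(kJ)$ is weakly positive by \cite[Theorem 1.1]{Fuj17}, hence nef because $T$ is a curve. Its pullback surjects onto $\OO(kJ)$, so $J$ is nef. But $K_Y\equiv0$, so $J$ is negative on the tautological section of $h$. This is a contradiction.

\medskip

\emph{Step 3.}
The face contracted by $g_i$ is spanned by negative extremal rays. By Step 2 and the Rigidity lemma, $f_i$ factors through $g_i$, so the $i$-th step is a step over $Y$. The fibre of $f_i$ is rationally connected with rational singularities, and Lemma \ref{lem:trivial} applies. The divisor $\Delta_i$ is locally a product, hence so is $\Delta_{i+1}$. This proves the claim for $i+1$.

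\medskip

\emph{Step 4.}
Let $(F_i,\Delta_{F_i})$ be the fibres over a fixed smooth point of $Y$. Each $g_i$ is locally a product over the connected base $Y$ and is not an isomorphism, so it is not an isomorphism on $F_i$. Thus the pairs $(F_i,\Delta_{F_i})$ form an MMP of the same length as the given one. The variety $F_0$ is rationally connected of dimension at most $n$, and $-m(K_{F_0}+\Delta_{F_0})$ is nef and Cartier. We conclude by Corollary \ref{cor:rc}.
\end{proof}

\section{Around termination for other boundaries}

Theorem \ref{thm:bounded} does not bound the degree of an arbitrary boundary along an MMP. It does, however, bound Cartier indices.

\begin{lemma}\label{lem:cartier}
There is $\ell=\ell(n,m)$ such that $\ell D$ is Cartier for every $(X,B+\M)\in\G(n,m)$ and every $\Q$-Cartier Weil divisor $D$ on $X$.
\end{lemma}

\begin{proof}
These varieties are of klt type, and they are bounded by Theorem \ref{thm:bounded}. The statement holds for every bounded family of projective varieties of klt type by \cite{HJ}.
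\end{proof}

Together with Theorem \ref{thm:index} and Lemma \ref{lem:lift}(b), this gives at once:

\begin{coro}
Let $(X,B+\M)\in\G(n,m)$ with $X$ $\Q$-factorial. Then every MMP of a klt pair $(X,\Gamma)$ with $\Gamma$ rational terminates.
\end{coro}

\begin{proof}[Proof of Theorem \ref{main2}]
Suppose that $(X,\Gamma)$ has an infinite MMP. By Lemma \ref{lem:lift}(a) we may assume that $X$ is the product \eqref{eq:product}.

\medskip

\emph{Step 1.}
Let $\Gamma'$ and $\Gamma_j$ be the restrictions of $\Gamma$ to general copies of $X'$ and $Y_j$ in $X$. These are klt boundaries. Since $H^1(Y_j,\OO_{Y_j})=0$, every line bundle on $X$ is an exterior product of line bundles on the factors. In particular, $K_X+\Gamma$ is $\Q$-linearly equivalent to the sum of the pullbacks of $K_{X'}+\Gamma'$ and of the $K_{Y_j}+\Gamma_j$.

As in the proof of Lemma \ref{lem:trivial}, the first step is therefore a product of diagrams on the factors. Each of them is a step or an isomorphism, and at least one is a step. The new factors have rational singularities, so the vanishing of $H^1$ persists and we can repeat the argument. Hence one of the factors has an infinite MMP. By assumption, this factor is $(X',\Gamma')$.

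\medskip

\emph{Step 2.}
By Lemma \ref{lem:lift}(b) there is an infinite extremal MMP $(X'_i,\Gamma'_i)$ of $(X',\Gamma')$. Let $X'\to\mathcal A$ be the locally trivial fibration over an abelian variety, and let $F$ be its fibre. Then $F$ is a rationally connected manifold with $-K_F$ nef. Negative extremal rays are spanned by rational curves, so all steps are over $\mathcal A$.

By Lemma \ref{lem:trivial}, over small balls $U\subseteq\mathcal A$ the map $X'\dashrightarrow X'_i$ is the product of $U$ with a birational contraction $F\dashrightarrow F_i$. In particular, $F_i$ underlies a member of $\G(\dim F,1)$. Choose $k>0$ such that $k\Gamma'$ is integral. The line bundle $\OO(k(K_{X'}+\Gamma'))$ on $F\times U$ comes from $F$. Hence the reflexive sheaf $\OO(k(K_{X'_i}+\Gamma'_i))$ on $F_i\times U$ comes from a $\Q$-Cartier Weil divisor on $F_i$. By Lemma \ref{lem:cartier}, the divisors $k\ell(K_{X'_i}+\Gamma'_i)$ are all Cartier, with $\ell=\ell(\dim F,1)$. This contradicts Theorem \ref{thm:index}.
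\end{proof}

\begin{proof}[Proof of Corollary \ref{uncond}]
By Theorem \ref{main2} and Lemma \ref{lem:lift}(b), it suffices to consider extremal MMPs of klt pairs $(Y_j,\Gamma_j)$ with rational boundaries. If $Y_j$ is symplectic, they terminate by \cite{LP16}. Otherwise $\dim Y_j\leq5$ and $K_{Y_j}+\Gamma_j\sim_\Q\Gamma_j\geq0$. By \cite{Bir07}, termination for such pairs follows from the ACC for log canonical thresholds \cite{HMX14} and from termination in dimension at most $4$ \cite{OAI26c}.
\end{proof}

\end{document}
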